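\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\title[Norm inflation for gravity water waves]{Long time norm inflation for irrotational gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two-dimensional periodic gravity water waves without vorticity.
For every large $s$ and every depth, we construct smooth solutions whose $H^s$ norm grows from $\eps$ to $\eps^{-1}$.
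In infinite depth, growth by a factor $K$ takes a time $O(\eps^{-3}\log K)$.
Hence the stability time $\eps^{-3}$ of Berti, Feola, and Pusateri, Comm. Pure Appl. Math. 76 (2023), 1416--1494, is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial value problem for the gravity water wave system
\begin{equation}\label{WW}
\begin{aligned}
&\partial_t\eta=G_h(\eta)\psi,\\
&\partial_t\psi=-\eta-\frac12(\partial_x\psi)^2+\frac{(G_h(\eta)\psi+\partial_x\eta\,\partial_x\psi)^2}{2(1+(\partial_x\eta)^2)}
\end{aligned}
\end{equation}
for real valued functions $\eta(t,x)$ and $\psi(t,x)$, $x\in\T:=\R/2\pi\Z$.
The fluid occupies the region $\{-h<y<\eta(t,x)\}$ with $0<h\le\infty$, and $\psi$ is the trace of the velocity potential on the surface.
The Dirichlet--Neumann operator is $G_h(\eta)\psi=(\partial_y\Theta-\partial_x\eta\,\partial_x\Theta)|_{y=\eta}$.
Here, $\Theta$ is the bounded harmonic extension of $\psi$, with $\partial_y\Theta|_{y=-h}=0$ if $h<\infty$.
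This form of the irrotational Euler equations is due to Zakharov \cite{Zak} and to Craig and Sulem \cite{CS}.
We take $\eta$ and $\psi$ of mean zero and read the second equation modulo constants.

Local well-posedness of \eqref{WW} is classical (see \cite{Wu97,Lan05,Lan13,ABZ14,ABZ16,HIT}).
On the real line in infinite depth, small localized data give global solutions (\cite{IP,AD}).
On $\T$ there is no decay, and one asks for how long a solution of size $\eps$ in $H^s$ stays small.
For $h=\infty$, the absence of three-wave resonances gives the time $\eps^{-2}$ (see \cite{HIT}).
Dyachenko and Zakharov \cite{DZ} found that the nontrivial four-wave resonances have vanishing coefficients (see also \cite{CW}).
Berti, Feola, and Pusateri \cite{BFP} proved that, for large $s$, the solution stays $O(\eps)$ up to the time $c\eps^{-3}$.
Related estimates were obtained by Wu \cite{Wu20} and by Deng, Ionescu, and Pusateri \cite{DIP}.
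This time scale is expected to be optimal because five-wave resonances do not cancel (\cite{DLZ,CW}).
With surface tension, in contrast, sufficiently smooth solutions stay small up to any fixed power of $\eps^{-1}$ for almost all values of the parameters (\cite{BD,BMM}).

Growth of Sobolev norms is the quantitative form of the energy cascade (see Bourgain \cite{Bou}).
For the cubic Schr\"odinger equation on $\T^2$, Colliander et al.\ \cite{CKSTT} obtained growth from arbitrarily small to arbitrarily large norms.
A quasilinear version is in \cite{CGIS}, and Chen \cite{Che1,Che2} recently constructed unbounded orbits for the cubic half-wave and Schr\"odinger equations.
The results closest to ours are those of Maspero and Murgante \cite{MM} for a fractional quasilinear model, and of Langella et al.\ \cite{LMMT} for deep water with special nonzero values of a constant vorticity.
There, a resonance between two waves produces a quadratic transport field that drives energy to high frequencies.
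By \cite{BFP}, no growth occurs on the corresponding time scale for \eqref{WW} with $h=\infty$.
To our knowledge, it has been open whether still water is Lyapunov stable in $H^s$ for \eqref{WW}.
We show that it is not, and that the time scale $\eps^{-3}$ is sharp.

\begin{thm}\label{thm:deep}
Let $h=\infty$.
There exists $s_0$ such that for each $s\ge s_0$ there are $\eps_0,C>0$ with the following property.
If $0<\eps<\eps_0$ and $2\le K\le\eps^{-2}$, then \eqref{WW} has a smooth solution on an interval $[0,T]$ with $T\le C\eps^{-3}\log K$ such that
\begin{equation}\label{main}
\begin{gathered}
\|\eta(0)\|_{H^s}+\|\psi(0)\|_{H^{s+\frac12}}\le\eps,\qquad \|\eta(T)\|_{H^s}\ge K\eps,\\
\sup_{0\le t\le T}\|(\eta,\psi)(t)\|_{H^{10}}\le\eps^{0.99}.
\end{gathered}
\end{equation}
In particular, the $H^s$ norm of the surface can grow from $\eps$ to $\eps^{-1}$.
\end{thm}

The initial surface is a trigonometric polynomial of fixed degree, so our data are also $O(\eps)$ in the norm of \cite{BFP}, which includes the surface velocity in $H^{s-\frac12}$.
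Taking $K$ fixed and large, we see that the bound $O(\eps)$ in \cite{BFP} cannot hold on any time scale longer than $\eps^{-3}$.

Our argument resembles in outline the approach to norm inflation in Okamoto \cite{Oka}, which builds on \cite{BT,IO,Oh} and has two steps.
One finds a term of the power series expansion that does not oscillate, so that it grows linearly in time and dominates the later terms.
One then reaches a general datum by adding a high frequency perturbation to it and comparing solutions in an auxiliary norm in which the flow is Lipschitz.

Both steps have loose analogues here, but for \eqref{WW} the non-oscillating term appears in the paths of the surface particles.
Three waves with wave numbers $1$, $n^2$, $(n+1)^2$ have time frequencies $1$, $n$, $n+1$.
At cubic order they create a steady surface drift of wave number $2n$, whose coefficient is not zero (Lemma \ref{lem:drift}).
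For suitable amplitudes, the particles lock to this drift, and part of the surface is compressed at a rate comparable to $\eps^3$.
A short wave placed there is shortened, and its $H^s$ norm grows.
We need no long time energy estimate: if the $H^s$ norm becomes large too early, the theorem already holds.
This allows us to use normal forms that lose derivatives.

The shortening of waves by a converging current goes back to Longuet-Higgins and Stewart \cite{LHS}, and it also underlies \cite{MM,LMMT}.
The passage from Lagrangian stretching to nonlinear instability in a strong norm follows an idea of Koch \cite{Koc} for the Euler equations.
Formally, our drift coefficient is a limit of the five-wave coefficient of \cite{DLZ} as two wave numbers tend to infinity.

We also treat a flat bottom.
No condition on the depth is required.

\begin{thm}\label{thm:finite}
Let $0<h<\infty$ and $s\ge s_0$.
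For sufficiently small $\eps>0$ and $2\le K\le\eps^{-2}$, the system \eqref{WW} has a smooth solution satisfying \eqref{main} with $T\le\eps^{-3}|\log\eps|^{3s}$.
\end{thm}

Thus the almost global bounds of \cite{BD,BMM} have no analogue for pure gravity waves at any depth.

\begin{rmk}
Our solutions also solve the three-dimensional problem over any rectangular torus.
The growth is finite for each solution.
We do not prove that a single solution is unbounded or becomes singular, so the theorems limit the time of stability and not the time of existence.
\end{rmk}

In \S\ref{sec:general}, we show that compression of the surface causes norm inflation near a general solution.
In \S\ref{sec:compress}, we construct small solutions that compress the surface.
Theorems \ref{thm:deep} and \ref{thm:finite} are proved in \S\ref{sec:proof} and \S\ref{sec:finite}.

We close this section with notation.
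Integrals over $\T$ are taken with respect to $dx/2\pi$.
For $f=\sum f_ke^{ikx}$, we put $\|f\|_{H^s}^2=\sum\max(1,|k|)^{2s}|f_k|^2$, and $|D|$ is the multiplier $|k|$.
The norm of a pair is the sum of the norms.
Smooth means $C^\infty$, and $A\lesssim B$ means $A\le CB$.

\section{Norm inflation near a general solution}\label{sec:general}

The velocity $(V,B)$ on the surface and the Taylor coefficient $\fa$ are
\[
B=\frac{G_h(\eta)\psi+\partial_x\eta\,\partial_x\psi}{1+(\partial_x\eta)^2},\qquad
V=\partial_x\psi-B\partial_x\eta,\qquad
\fa=1+\partial_tB+V\partial_xB .
\]
We use the following standard facts (see \cite{Lan05,Lan13,AM,ABZ14}, and \cite{ABZ16,HIT,BMV} for the periodic setting).

\begin{itemize}
\item[(A1)] For an integer $r\ge3$, the map $(\eta,\psi)\mapsto G_h(\eta)\psi$ is real analytic from $\{\eta\in H^r:\min\eta>-h\}\times H^r$ to $H^{r-1}$.
The operator $G_h(\eta)$ is symmetric and nonnegative, it annihilates constants, and $G_\infty(0)=|D|$.
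For smooth $\eta$, the operator $G_h(\eta)-|D|$ is bounded on $L^2$, locally uniformly in $\eta$.
\item[(A2)] The derivative of $G_h(\eta)\psi$ with respect to $\eta$ in the direction $\zeta$ is $-G_h(\eta)(B\zeta)-\partial_x(V\zeta)$.
In the unknowns $\zeta=\delta\eta$ and $\phi=\delta\psi-B\delta\eta$, the linearization of \eqref{WW} at a solution is
\begin{equation}\label{lin}
\partial_t\zeta+\partial_x(V\zeta)-G_h(\eta)\phi=0,\qquad
\partial_t\phi+V\partial_x\phi+\fa\zeta=0.
\end{equation}
\item[(A3)] Smooth data with $\min\eta>-h$ and $\fa>0$ generate a unique local smooth solution.
Moreover, there is an integer $r_0\ge10$ with the following property.
Call a smooth solution \emph{regular} if
\[
\|(\eta,\psi)\|_{H^{r_0}}\le1,\qquad \eta\ge-\tfrac h2,\qquad \tfrac12\le\fa\le2 .
\]
A regular solution on a bounded interval $[0,T)$ extends smoothly beyond $T$.
The difference $d$ of two regular solutions on $[0,T]$ satisfies $\|d(t)\|_{H^{r_0-2}}\le C(T,h)\|d(0)\|_{H^{r_0}}$.
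\end{itemize}

The horizontal position of a surface particle and its Jacobian are defined by
\[
\partial_tX(t,\beta)=V(t,X(t,\beta)),\qquad X(0,\beta)=\beta,\qquad J=\partial_\beta X>0 .
\]

\begin{prop}\label{prop:general}
Let $s>2r_0$, $T\ge1$, $\delta>0$, and $0<J_0\le1$.
Let $\chi\in C^\infty(\T;\R)$ satisfy $\|\chi\|_{L^2}=1$.
Let $(\eta,\psi)$ be a regular solution on $[0,T]$ with $J\le J_0$ on $[T-1,T]\times\supp\chi$.
Assume that for all large $N\in\mathbb N$ the data
\[
\eta^N(0)=\eta(0),\qquad \psi^N(0)=\psi(0)+\delta N^{-s-\frac12}\chi\cos Nx
\]
generate a regular solution on $[0,T]$.
Then
\[
\liminf_{N\to\infty}\sup_{0\le t\le T}\|\eta^N(t)\|_{H^s}\ge\frac\delta3(2J_0)^{-s}.
\]
\end{prop}

\begin{proof}
Constants in this proof may depend on everything except $N$.
Put
\[
\zeta=\delta^{-1}N^s(\eta^N-\eta),\qquad \phi=\delta^{-1}N^s(\psi^N-\psi)-B\zeta .
\]
By (A3), the two solutions differ by $O(N^{r_0-s})$ in $H^{r_0-2}$.
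By (A1), (A2), and Taylor's formula, $(\zeta,\phi)$ solves \eqref{lin} up to an error $O(N^{2r_0-s})=o(1)$ in $H^1$.
Its initial value is $(0,N^{-\frac12}\chi\cos Nx)$.
As for $\psi$, we regard $\phi$ modulo constants.

A real solution of \eqref{lin} with a right hand side $F$ satisfies
\begin{equation}\label{energy}
\frac{dE}{dt}\lesssim E+\|F\|_{L^2\times H^{\frac12}}^2,\qquad E:=\int(\fa\zeta^2+\phi|D|\phi).
\end{equation}
Indeed, the two terms $\int\fa\zeta|D|\phi$ cancel, and $G_h(\eta)-|D|$ is bounded.
The transport terms are $O(E)$ by integration by parts and because the symmetric part of $|D|V\partial_x$ has order at most one.

We construct an approximate solution.
As functions of $(t,\beta)$, set
\[
c=\frac{\fa\circ X}{J},\qquad S=\int_0^t\sqrt c\,dt',\qquad
A=\chi\Big(\frac{c}{c|_{t=0}}\Big)^{\frac14}\exp\Big(\frac i2\int_0^t\sqrt c\,\partial_\beta S\,dt'\Big),
\]
and
\begin{align*}
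f&=N^{-\frac12}A\cos(\sqrt NS)e^{iN\beta},\\
g&=-c^{-1}\partial_tf=c^{-\frac12}A\sin(\sqrt NS)e^{iN\beta}+O(N^{-\frac12}).
\end{align*}
From $(\partial_tS)^2=c$ and $c^{-\frac12}\partial_tA+\partial_t(c^{-\frac12}A)=iA\partial_\beta S$, we get
\begin{equation}\label{wkb}
\partial_tg+i\partial_\beta f=O(N^{-\frac12}).
\end{equation}
Define $\tilde\zeta$ and $\tilde\phi$ by $J\,\tilde\zeta\circ X=g$ and $\tilde\phi\circ X=f$.
The second equation in \eqref{lin} then holds exactly.

The $k$-th Fourier coefficients of $\tilde\zeta$ and $\tilde\phi$ are integrals in $\beta$ with phases $N\beta\pm\sqrt NS-kX$.
The derivative of the phase is $N-kJ+O(\sqrt N)$.
Repeated integration by parts shows that the part of $\tilde\phi$ with $k\le0$ is $O(N^{-\infty})$ in every Sobolev norm.
Hence, by (A1), $G_h(\eta)\tilde\phi=-i\partial_x\tilde\phi+O(N^{-\frac12})$ in $L^2$.
Since
\[
J\,\big(\partial_t\tilde\zeta+\partial_x(V\tilde\zeta)+i\partial_x\tilde\phi\big)\circ X=\partial_tg+i\partial_\beta f,
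\]
the first equation in \eqref{lin} holds up to $O(N^{-\frac12})$ in $L^2$ by \eqref{wkb}.
We also have $\tilde\zeta(0)=O(N^{-\frac12})$ and $\Re\tilde\phi(0)=\phi(0)$.
Thus \eqref{energy} yields
\[
\sup_{0\le t\le T}\|\zeta-\Re\tilde\zeta\|_{L^2}\to0 .
\]

Let $\Pi$ be the projection onto $|k|\ge N/(2J_0)$.
The same integration by parts gives $(1-\Pi)\tilde\zeta\to0$ in $L^2$, uniformly on $[T-1,T]$.
Averaging the oscillations in $\beta$ and then in $t$, where $\partial_tS>0$, we obtain
\begin{align*}
\lim_{N\to\infty}\int_{T-1}^T\|\Pi\zeta\|_{L^2}^2\,dt
&=\frac14\int_{T-1}^T\!\int\frac{|A|^2}{cJ}\,dt\\
&=\frac14\int_{T-1}^T\!\int\frac{\chi^2}{(J\,(\fa\circ X)\,\fa|_{t=0})^{\frac12}}\,dt\ge\frac18 .
\end{align*}
Finally, $\|\Pi\eta\|_{H^s}\to0$ because $\eta$ is smooth.
Therefore
\[
\|\eta^N(t)\|_{H^s}\ge\delta(2J_0)^{-s}\|\Pi\zeta(t)\|_{L^2}-o(1),
\]
and the claim follows.
\end{proof}

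The next lemma lets us handle large finite depths together with $h=\infty$.

\begin{lem}\label{lem:depth}
Let $r\ge3$ be an integer, $h\ge4$, and $\|\eta\|_{H^{r+2}}\le\frac12$.
Then
\[
\|G_h(\eta)f-G_\infty(\eta)f\|_{H^{r-1}}\le C_re^{-h}\|f\|_{H^r}.
\]
\end{lem}

\begin{proof}
Note that $|\eta|<1$.
Let $\Theta_h$ and $\Theta_\infty$ be the two harmonic extensions of $f$.
We have $\|\nabla\Theta_\infty\|_{L^2}\lesssim\|f\|_{H^r}$.
Expanding $\Theta_\infty$ in a Fourier series in $\{y\le-1\}$, we see that $\partial_y\Theta_\infty(\cdot,-h)$ has mean zero and $L^2$ norm $O(e^{-h}\|f\|_{H^r})$.
The harmonic function $\Theta_\infty-\Theta_h$ has this Neumann datum on the bottom and vanishes on the surface.
Green's formula and the trace inequality modulo constants on $\T\times(-h,-h+1)$ give
\[
\|\nabla(\Theta_\infty-\Theta_h)\|_{L^2}\lesssim e^{-h}\|f\|_{H^r}.
\]
Elliptic regularity near the surface, which is of class $C^{r+1}$, completes the proof.
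\end{proof}

\section{Compression of the free surface}\label{sec:compress}

This section is devoted to the following statement, in which nothing depends on $s$.

\begin{prop}\label{prop:compress}
There exist an integer $M\ge r_0$, constants $c_1,\lambda>0$, an interval $I\subset\T$, and data $(\eta_0^\eps,\psi_0^\eps)$ with the following properties.
The data are trigonometric polynomials of fixed degree with coefficients $O(\eps)$.
Let $\eps$ be sufficiently small, $10|\log\eps|\le h\le\infty$, and $T\le c_1\eps^{-3}|\log\eps|$.
If the smooth solution with these data exists on $[0,T]$ and
\begin{equation}\label{apriori}
\sup_{0\le t\le T}\|(\eta,\psi)(t)\|_{H^M}\le\eps^{0.99},
\end{equation}
then $J(t,\beta)\le2e^{-\lambda\eps^3t}$ on $[0,T]\times I$.
\end{prop}

We begin with three algebraic lemmas for $h=\infty$.
Set
\[
u=\frac1{\sqrt2}\big(|D|^{-\frac14}\eta+i|D|^{\frac14}\psi\big)=\sum_{k\ne0}u_ke^{ikx}.
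\]
Then \eqref{WW} reads $\partial_tu_k=-i\partial_{\overline u_k}\cH$, where
\[
\cH=\frac12\int(\eta^2+\psi G_\infty(\eta)\psi)=\cH_2+\cH_3+\cdots,\qquad \cH_2=\sum_{k\ne0}|k|^{\frac12}|u_k|^2 .
\]
Write $u_k^+=u_k$ and $u_k^-=\overline u_k$.
The monomial $u_{l_1}^{\sigma_1}\cdots u_{l_d}^{\sigma_d}$ has \emph{wave number} $\sum\sigma_il_i$ and \emph{frequency} $\sum\sigma_i|l_i|^{\frac12}$.
A \emph{tempered polynomial} is a finite sum of expressions
\[
F(u;x)=\sum_{\sigma,l}c_{\sigma,l}\,u_{l_1}^{\sigma_1}\cdots u_{l_d}^{\sigma_d}e^{i(\sigma_1l_1+\dots+\sigma_dl_d)x},\qquad
|c_{\sigma,l}|\le C\max_i|l_i|^C,
\]
with $d\ge1$.
A real tempered polynomial that does not depend on $x$ is called a Hamiltonian.

This class is closed under products, differentiation in $x$, and passage to Hamiltonian vector fields.
It is also closed under substitution of a tempered polynomial for $u$ and differentiation along one, because each coefficient of the result is a sum of a bounded number of products of the original coefficients.
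By (A1) and translation invariance, the Taylor coefficients of $\cH$ and $V$ are tempered.
We write $O_d$ for a formal power series that starts at degree $d$.

\begin{lem}\label{lem:nf}
There exist tempered polynomials $\Phi(u)=u+O_2$ and $\Psi(w)=w+O_2$ of mean zero, a Hamiltonian $\cK=\cH_2+\cK_4+\dots+\cK_7$, and real tempered polynomials $\rho$ and $U=U_2+U_3$ with the following properties.
Every monomial in $\cK$ and $U$ has frequency zero, and $\Phi(\Psi(w))=w+O_7$.
For $w=\Phi(u)$ and $Y=x+\rho(w;x)$, the system \eqref{WW} with $h=\infty$ gives the formal identities
\begin{align}
\partial_tw_k&=-i\partial_{\overline w_k}\cK(w)+O_7,\label{nf1}\\
(\partial_t+V\partial_x)Y&=U(w;Y)+O_4.\label{nf2}
\end{align}
Subscripts on $\cK$ and $U$ denote the degree.
\end{lem}

\begin{proof}
A nonzero frequency of a monomial of degree $d$ is an algebraic integer with at most $2^d$ conjugates, each bounded by $d\max|l_i|^{\frac12}$.
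Their product is a nonzero integer, so the frequency is at least $(d\max|l_i|^{\frac12})^{-2^d}$ in modulus.
Hence, division by nonzero frequencies preserves tempered polynomials.

We may therefore remove the monomials of nonzero frequency in $\cH$ of degrees $3,\dots,7$ successively by formal Lie series.
No cubic term remains, since the square root is strictly subadditive.
We obtain $\Phi$ and $\Psi$ by truncating the resulting transformation and its inverse at degree six.

Next, express $V$ as a formal series in $w$ and expand $U(w;x+\rho)$ in $\rho$.
The part of \eqref{nf2} of degree $d\le3$ has the form $\mathcal D\rho_d+F_d=U_d$.
Here, $F_d$ is a real tempered polynomial determined by the earlier steps, and $\mathcal D$ multiplies a monomial by $-i$ times its frequency.
We let $U_d$ be the part of $F_d$ of frequency zero and solve for $\rho_d$.
Clearly $U_1=0$.
\end{proof}

Since there is no cubic resonance, $\cK_4$ does not depend on the choices above.
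It is the Dyachenko--Zakharov Hamiltonian (\cite{DZ,CW}; see \cite{BFP}).
It is a function of the actions $|w_k|^2$ alone.
If $w$ is supported on positive $k$, then in our normalization
\begin{equation}\label{ZD}
\cK_4=\frac12\sum_{k>0}k^3|w_k|^4+2\sum_{0<l<k}kl^2|w_k|^2|w_l|^2 .
\end{equation}

We now fix the three waves.
Let $n=200$ and
\[
(\omega_1,\omega_2,\omega_3)=(1,n,n+1),\qquad k_i=\omega_i^2,\qquad \kappa=k_3-k_1-k_2=2n .
\]
We call $k_1,k_2,k_3$ the \emph{inner} modes and all other modes \emph{outer}.
We put $I_i=|w_{k_i}|^2$.

\begin{lem}\label{lem:arith}
Consider a monomial of degree at most seven and of frequency zero.
\begin{itemize}
\item[(i)] If its wave number is zero and it has no outer factor, then it is a product of the $I_i$.
\item[(ii)] If its wave number is zero, then it cannot have exactly one outer factor.
\item[(iii)] If its degree is at most three and it has no outer factor, then it is one of the $I_i$, or $w_{k_3}\overline w_{k_1}\overline w_{k_2}$, or the conjugate of the latter.
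\end{itemize}
\end{lem}

\begin{proof}
Let $\ell_i$ be the exponent of $w_{k_i}$ minus that of $\overline w_{k_i}$.
Put $p=\ell_1+\ell_3$ and $q=\ell_2+\ell_3$, so that $|p|,|q|,|\ell_3|\le7$.
The inner factors have total frequency $p+qn$ and total wave number $p+2\ell_3n+qn^2$.
If there is no outer factor, then $p=q=0$, that is, $\ell=\ell_3(-1,-1,1)$.
This proves (i) and (iii).

For (ii), we may assume by conjugation that the outer factor is $\overline w_k$.
Then
\[
k=p+2\ell_3n+qn^2=\pm(p+qn)^2,\qquad p+qn>0 .
\]
This is a polynomial relation for $n$ with integer coefficients of modulus less than $n$.
Hence $p=\pm p^2$, $q=\pm q^2$, and $\ell_3=\pm pq$.
The minus sign contradicts $p+qn>0$.
The plus sign gives $p,q\in\{0,1\}$, and then $k$ is an inner mode.
\end{proof}

The next lemma identifies the term responsible for the growth.

\begin{lem}\label{lem:drift}
If $w$ is supported on the inner modes, then
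\[
U(w;x)=2\sum_{i=1}^3k_i^2I_i+\gamma\Re\big(w_{k_3}\overline w_{k_1}\overline w_{k_2}e^{i\kappa x}\big),
\]
where $\gamma=2^{\frac72}k_1k_2\omega_3(\omega_1\omega_2\omega_3)^{\frac12}>0$.
\end{lem}

\begin{proof}
Let $Z(t,\beta)=X+i\eta(t,X)$ be the position of a surface particle, with any labeling $\beta$.
Then $Z_t=(V+iB)\circ X$.
Thus $\overline Z_t$ is the boundary value of a periodic holomorphic function that vanishes as $y\to-\infty$, and Cauchy's theorem gives
\begin{equation}\label{holo}
\int\overline Z_tZ_\beta=0,\qquad \int e^{-ijZ}\,\overline Z_{t\beta}=0\quad(j=1,2,\dots).
\end{equation}
The pressure is constant on the surface, so the Euler equation gives
\begin{equation}\label{euler}
\Re\big((Z_{tt}+i)\overline Z_\beta\big)=0 .
\end{equation}
These identities hold for all small smooth solutions, and hence as identities of formal power series.
We use them modulo $O_4$.

Because $\cK_4$ depends only on the actions, \eqref{nf1} preserves the inner modes modulo $O_4$.
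We label the particles by the value $\beta$ of $Y$ at $t=0$, and we put
\[
e_l=i\sqrt{2\omega_l}\,w_{k_l}e^{ik_lY}\qquad(l=1,2,3).
\]
Inverting $Y=X+\rho(w;X)$, we can write $Z=Y+P$, where $P=P_1+P_2+P_3$ is a polynomial in the $e_l$ and $\overline e_l$.
Along a particle, $\partial_tY=U$ and $\partial_te_l=-i\omega_le_l$, up to multiples of the $|e_m|^2e_l$ and terms $O_4$.
We evaluate \eqref{holo} and \eqref{euler} at $t=0$, where $Y=\beta$, and compare the coefficients of the monomials.

At degree one, $V+iB=\partial_x\psi+i|D|\psi=-i\sum\omega_le_l$.
Hence,
\[
P_1=\sum_le_l,\qquad \overline Z_{t\beta}=\sum_l\omega_lk_l\overline e_l+O_2 .
\]
By Lemma \ref{lem:arith} (iii), $U_2$ does not depend on $x$.
The first identity in \eqref{holo} therefore gives $U_2=\sum\omega_lk_l|e_l|^2=2\sum k_l^2I_l$.
The second identity says that a monomial of wave number $j\ge1$ has the same coefficient in
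\begin{equation}\label{compare}
\overline Z_t\qquad\text{and in}\qquad\Big(P-\frac{ij}2P^2\Big)\overline Z_{t\beta}.
\end{equation}
Since $\partial_t^2P_1\,\partial_\beta\overline P_1=i|\sum k_le_l|^2+O_4$, the part of \eqref{euler} of degree two is
\begin{equation}\label{euler2}
\Re(\partial_t^2P_2-i\partial_\beta P_2)=O_3 .
\end{equation}

Applying \eqref{compare} to $e_me_l$, we see that $P_2$ has no term $\overline e_m\overline e_l$.
Then \eqref{euler2} and $k_m+k_l\ne(\omega_m+\omega_l)^2$ show that $P_2$ has no term $e_me_l$.
Thus $P_2=\sum p_{ml}e_m\overline e_l$.
For $m>l$, put $\nu=\omega_m-\omega_l$.
The coefficients of $e_m\overline e_l$ in \eqref{compare} and \eqref{euler2} give
\[
-i\nu\,\overline{p_{lm}}=\omega_lk_l,\qquad
(k_m-k_l-\nu^2)p_{ml}=(k_m-k_l+\nu^2)\overline{p_{lm}} .
\]
The two factors in parentheses are $2\nu\omega_l$ and $2\nu\omega_m$.
Therefore
\[
p_{ml}=\frac{i\omega_mk_l}{\omega_m-\omega_l}\qquad(m>l).
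\]

Finally, we apply \eqref{compare} to $e_3\overline e_1\overline e_2$, which has wave number $\kappa$ and frequency zero.
It does not occur in $\partial_t\overline P$, so its coefficient in $\overline Z_t$ is its coefficient in $U_3$.
It occurs neither in $P_1^2\overline Z_{t\beta}$ nor in $P_1\overline Z_{t\beta}$, the latter because $P_2$ has no term $e_1e_2$.
Its coefficient in $P_2\overline Z_{t\beta}$ is
\[
p_{31}\omega_2k_2+p_{32}\omega_1k_1=2ik_1k_2\omega_3 .
\]
By Lemma \ref{lem:arith} (iii), $U_3=2\Re(2ik_1k_2\omega_3\,e_3\overline e_1\overline e_2)$, which is the stated formula.
\end{proof}

We choose the amplitudes so that the resonance $\omega_3=\omega_1+\omega_2$ survives the quadratic frequency shifts seen by a particle.
By \eqref{ZD} and Lemma \ref{lem:drift}, these shifts are
\[
\Omega_i:=\partial_{I_i}\cK_4-k_iU_2=-k_i^3I_i-2\sum_{l>i}k_ik_l(k_l-k_i)I_l .
\]
In the linear form $\Omega_3-\Omega_1-\Omega_2$, the coefficients of $I_1$ and $I_2$ are positive.
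The coefficient of $I_3$ is
\[
-k_3\big(k_3^2-2k_1(k_3-k_1)-2k_2(k_3-k_2)\big)=-k_3(n^2+1)^2<0 .
\]
Hence, we can fix $a_1,a_2,a_3>0$ such that
\begin{equation}\label{lock}
\Omega_3-\Omega_1-\Omega_2=0\qquad\text{when } I_i=\eps^2a_i^2\quad(i=1,2,3).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:compress}]
We define $(\eta_0^\eps,\psi_0^\eps)$ by
\[
u(0)=\Psi\Big(\eps\sum_{i=1}^3a_ie^{ik_ix}\Big).
\]
This is a trigonometric polynomial of fixed degree with coefficients $O(\eps)$.
Let $w(t)=\Phi(u(t))$, and let $z$ be the outer part of $w$.
Then $w_{k_i}(0)=\eps a_i+O(\eps^7)$ and $\|z(0)\|_{L^2}=O(\eps^7)$.

We first turn \eqref{nf1} and \eqref{nf2} into estimates.
Truncate the Taylor series of the equation and of $V$ at degree six.
Then only finitely many tempered polynomials occur in these identities, including the terms of higher degree.
Choose an integer $m\ge r_0$ so large that, for each of their homogeneous parts and each $r\ge0$, the multilinear map with coefficients $|c_{\sigma,l}|$ is bounded from $H^{r+m}\times\dots\times H^{r+m}$ to $H^{r+4}$.
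Put $M=40m$.
By \eqref{apriori},
\begin{equation}\label{whigh}
\|u\|_{H^{M-1}}+\|w\|_{H^{M-m-1}}\lesssim\eps^{0.99}.
\end{equation}
By (A1), the truncation errors are $O(\eps^{6.9})$ in $H^{2m}$.
By Lemma \ref{lem:depth}, replacing $G_h$ by $G_\infty$ changes $\partial_tu$ and $V$ by $O(\eps^{10})$ in the same norm.
Consequently, \eqref{nf1} holds with an error $O(\eps^{6.9})$ in $L^2$, and \eqref{nf2} holds with an error $O(\eps^{3.9})$ in $C^1(\T)$.

Next, we show that the solution stays close to the three waves.
Assume that
\begin{equation}\label{boot}
\|z\|_{L^2}\le\eps^3,\qquad \tfrac12\eps a_i\le|w_{k_i}|\le2\eps a_i
\end{equation}
on $[0,t_1]\subset[0,T]$.
Interpolation with \eqref{whigh} gives $\|z\|_{H^m}\lesssim\eps^{2.9}$.

A monomial of $\cK$ contributes to $\frac d{dt}\|z\|_{L^2}^2$ only if it has unequal numbers of conjugated and unconjugated outer factors.
Thus $\cH_2$ and $\cK_4$ do not contribute.
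By Lemma \ref{lem:arith} (ii), no monomial has exactly one outer factor.
If the outer factors are $w_kw_l$ or $\overline w_k\overline w_l$, then $|k|^{\frac12}+|l|^{\frac12}\le5\omega_3$, since the frequency is zero.
There are finitely many such monomials, and they contribute $O(\eps^3\|z\|_{L^2}^2)$ without loss of derivatives.
The monomials with at least three outer factors contribute $O(\eps^2\|z\|_{H^m}^3)$.
Therefore,
\[
\frac d{dt}\|z\|_{L^2}^2\le C_1\eps^3\|z\|_{L^2}^2+C\eps^{9.9}
\]
with an absolute constant $C_1\ge1$.
Taking $c_1=1/(2C_1)$, we obtain
\[
\|z(t)\|_{L^2}^2\lesssim\eps^{6.9}e^{C_1\eps^3t}\le\eps^{6.4}.
\]
By Lemma \ref{lem:arith} (i) and (ii), the inner modes satisfy
\[
\partial_tw_{k_i}=-i\big(\omega_i+\partial_{I_i}(\cK_4+\cK_6)|_{z=0}\big)w_{k_i}+O(\eps\|z\|_{H^m}^2+\eps^{6.9}).
\]
The factor in parentheses is real, and the error is $O(\eps^{6.8})$.
Writing $w_{k_i}=|w_{k_i}|e^{i\theta_i}$ with $\theta_i(0)=O(\eps^6)$, we get
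\begin{equation}\label{inner}
|w_{k_i}|=\eps a_i+O(\eps^{3.7}),\qquad
\partial_t\theta_i=-\omega_i-\partial_{I_i}\cK_4+O(\eps^4),
\end{equation}
where $\partial_{I_i}\cK_4$ is evaluated at $z=0$ and $I_l=\eps^2a_l^2$.
These bounds improve \eqref{boot}.
By continuity, \eqref{boot} and \eqref{inner} hold on $[0,T]$.

We now follow the particles.
Put
\[
\varphi(t,x)=\kappa Y(t,x)+\theta_3(t)-\theta_1(t)-\theta_2(t)-\frac\pi2,\qquad
\lambda=\frac12\kappa\gamma a_1a_2a_3 .
\]
Dropping $z$ from $U(w;\cdot)$ costs $O(\eps\|z\|_{H^m})=O(\eps^{3.9})$ in $C^1$.
We combine \eqref{nf2}, Lemma \ref{lem:drift}, and \eqref{inner}.
The terms of order one cancel because $\omega_3=\omega_1+\omega_2$, and those of order $\eps^2$ cancel by \eqref{lock}.
Hence,
\begin{equation}\label{pend}
(\partial_t+V\partial_x)\varphi=-2\lambda\eps^3\sin\varphi+R,\qquad \|R(t)\|_{C^1}\lesssim\eps^{3.9}.
\end{equation}
Let $I=\{\beta:|\kappa\beta-\frac\pi2|\le\frac14\}$.
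For $\beta\in I$ we have $|\varphi(0,\beta)|<\frac12$.
The right hand side of \eqref{pend} points inward at $\varphi=\pm\frac12$, so $|\varphi(t,X(t,\beta))|\le\frac12$ on $[0,T]$.

We have $\partial_x\varphi=\kappa+O(\eps^{0.99})$ and $\partial_tJ=J\,(\partial_xV)\circ X$.
Differentiating \eqref{pend} in $x$, we obtain for $\beta\in I$
\[
\partial_t\log\big(J\,(\partial_x\varphi)\circ X\big)=-2\lambda\eps^3\cos(\varphi\circ X)+O(\eps^{3.9})\le-\lambda\eps^3 .
\]
Since $J(0,\beta)=1$, this gives $J\le2e^{-\lambda\eps^3t}$.
\end{proof}

\section{Proof of Theorem \ref{thm:deep}}\label{sec:proof}

We prove a version that is uniform in large depths.

\begin{prop}\label{prop:uniform}
There exists $s_0\ge2M+1$ such that for each $s\ge s_0$ there is $C_s\ge1$ with the following property.
Let $\eps$ be sufficiently small depending only on $s$.
Let $10|\log\eps|\le h\le\infty$ and $2C_s\le K\le\eps^{-2}$.
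Then \eqref{WW} has a smooth solution on an interval $[0,T]$ with $T\le C_s\eps^{-3}\log K$ that satisfies \eqref{apriori} and
\[
\|\eta(0)\|_{H^s}+\|\psi(0)\|_{H^{s+\frac12}}\le C_s\eps,\qquad \|\eta(T)\|_{H^s}=K\eps .
\]
\end{prop}

Theorem \ref{thm:deep} is the case $h=\infty$, with $(\eps,K)$ replaced by $(\eps/C_s,C_sK)$.
We first show that a solution remains under control for as long as its surface has not grown.

\begin{lem}\label{lem:apriori}
Let $s$ be sufficiently large, let $C_0>0$, and let $\eps$ be sufficiently small depending on $s$ and $C_0$.
Let $h\ge10|\log\eps|$.
Assume that a smooth solution on $[0,T)$ satisfies
\[
\|(\eta,\psi)(0)\|_{H^s}\le C_0\eps,\qquad \sup_{0\le t<T}\|\eta(t)\|_{H^s}\le\eps^{-1}.
\]
Then $\|(\eta,\psi)(t)\|_{H^M}\le\eps^{0.99}$ on $[0,T)$, and the solution is regular.
\end{lem}

\begin{proof}
Conservation of energy gives
\[
\int\big(\eta^2+\psi G_h(\eta)\psi\big)\lesssim\eps^2 .
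\]
By interpolation, $\|\eta\|_{H^{M+2}}\lesssim\eps^{0.995}$ if $s$ is large.
Hence (A1) and Lemma \ref{lem:depth} yield
\[
\|G_h(\eta)f-|D|f\|_{H^{r-1}}\lesssim\eps^{0.99}\|f\|_{H^r}\qquad(r=3,\dots,M).
\]
We use this bound together with the Cauchy--Schwarz inequality for the nonnegative form $G_h(\eta)$.
Since $\partial_t\eta=G_h(\eta)\psi$, we get
\begin{equation}\label{psi}
\|\partial_t\eta\|_{H^{-3}}\lesssim\eps,\qquad \|\psi\|_{H^M}\lesssim\|\partial_t\eta\|_{H^{M-1}} .
\end{equation}

Assume that $\|\psi\|_{H^M}\le1$ on $[0,t_1]$.
By (A2),
\begin{equation}\label{etatt}
\partial_t^2\eta=G_h(\eta)(\partial_t\psi-B\partial_t\eta)-\partial_x(V\partial_t\eta),
\end{equation}
so the Fourier coefficients of $\eta$ satisfy $|\partial_t^2\eta_k|\lesssim1$ on $[0,t_1]$.
We also have $|\eta_k|\le\eps^{-1}|k|^{-s}$.
Moreover, $|\partial_t\eta_k(0)|\lesssim|k|^{-\frac s2}$ by (A1) and Lemma \ref{lem:depth} with $r=\lfloor s\rfloor-2$.
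Put $\tau=|k|^{-\frac s2}$.
We apply Taylor's formula on $[t-\tau,t]$ if $t\ge\tau$, and we integrate $\partial_t^2\eta_k$ from $0$ otherwise.
In both cases,
\[
|\partial_t\eta_k(t)|\lesssim\eps^{-1}|k|^{-\frac s2}.
\]
Thus $\|\partial_t\eta\|_{H^{\frac s2-1}}\lesssim\eps^{-1}$.
Interpolating and using \eqref{psi}, we obtain $\|\psi\|_{H^M}\lesssim\eps^{0.995}$ if $s$ is large.
By continuity, this holds on $[0,T)$, which proves the first claim.
Finally, \eqref{WW} and \eqref{etatt} give $\fa=1+O(\eps^{0.99})$, so the solution is regular.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
Take $s_0\ge\max(2M+1,3/(\lambda c_1))$ so large that Lemma \ref{lem:apriori} applies.
Fix a real $\chi\in C^\infty(\T)$ supported in $I$ with $\|\chi\|_{L^2}=1$.
We consider the data
\begin{equation}\label{family}
(\eta_0^\eps,\psi_0^\eps)\qquad\text{and}\qquad
(\eta_0^\eps,\psi_0^\eps+\eps N^{-s-\frac12}\chi\cos Nx),\quad N\in\mathbb N .
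\end{equation}
Their norms in $H^s\times H^{s+\frac12}$ are at most $C_s\eps$.
Set
\[
T_1=1+\frac1{\lambda\eps^3}\Big(\log4+\frac{\log(4K)}s\Big).
\]
After increasing $C_s$, we have $T_1\le C_s\eps^{-3}\log K$.
Since $K\le\eps^{-2}$ and $s\ge3/(\lambda c_1)$, we also have $T_1\le c_1\eps^{-3}|\log\eps|$ for small $\eps$.

By Lemma \ref{lem:apriori} and (A3), each solution with data \eqref{family} remains smooth and regular, and satisfies \eqref{apriori}, up to and including the first time at which $\|\eta\|_{H^s}=K\eps$.
If this time is at most $T_1$ for one of them, the proposition is proved.

Suppose that this never happens.
Then all these solutions are regular on $[0,T_1]$, and they satisfy \eqref{apriori} and $\|\eta\|_{H^s}<K\eps$ there.
Proposition \ref{prop:compress} applies to the first of them and gives
\[
J\le J_0:=2e^{-\lambda\eps^3(T_1-1)}=\tfrac12(4K)^{-\frac1s}\qquad\text{on }[T_1-1,T_1]\times I .
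\]
Proposition \ref{prop:general} with $\delta=\eps$ now yields
\[
K\eps\ge\liminf_{N\to\infty}\sup_{0\le t\le T_1}\|\eta^N(t)\|_{H^s}\ge\frac\eps3(2J_0)^{-s}=\frac43K\eps,
\]
a contradiction.
\end{proof}

\section{Norm inflation in finite depth}\label{sec:finite}

We prove Theorem \ref{thm:finite} by scaling.
Let $L\in\mathbb N$.
If $(\eta,\psi)$ solves \eqref{WW} with depth $Lh$, then
\[
\eta^{(L)}(t,x)=L^{-1}\eta(\sqrt L\,t,Lx),\qquad
\psi^{(L)}(t,x)=L^{-\frac32}\psi(\sqrt L\,t,Lx)
\]
solves \eqref{WW} with depth $h$.
This transformation multiplies both $\|\eta\|_{H^s}$ and $\|\psi\|_{H^{s+\frac12}}$ by $L^{s-1}$.

Given $h$, $s$, $\eps$, and $K$, we take
\[
L=\lceil20h^{-1}|\log\eps|\rceil,\qquad \mu=C_s^{-1}L^{1-s}\eps .
\]
For small $\eps$ we have $\mu\ge\eps^2$, and hence $Lh\ge10|\log\mu|$.
We also have $2C_s\le C_sK\le\mu^{-2}$.
We apply Proposition \ref{prop:uniform} with $(\eps,h,K)$ replaced by $(\mu,Lh,C_sK)$ and rescale the solution.
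Its initial norm is at most $L^{s-1}C_s\mu=\eps$.
The $H^s$ norm of its surface equals $L^{s-1}C_sK\mu=K\eps$ at a time
\[
T\le C_sL^{-\frac12}\mu^{-3}\log(C_sK)\le\eps^{-3}|\log\eps|^{3s}.
\]
Up to that time, the $H^{10}$ norm of the solution is at most $L^9\mu^{0.99}\le\eps^{0.99}$.
This proves \eqref{main}. \qed

\end{document}
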